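# Free actions of Qd(p) on products of two spheres, and a counterexample to the Benson–Carlson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$ we construct a free action of $\mathrm{Qd}(p)=(\mathbb Z/p)^2\rtimes \mathrm{SL}_2(p)$ on a finite complex homotopy equivalent to a product of two spheres. We then show that only finitely many pairs of dimensions admit such an action. It follows that some finite groups of rank two act freely on no finite complex homotopy equivalent to a product of two spheres.

## 1. Introduction

The rank of a finite group is the largest rank of an elementary abelian subgroup. Benson and Carlson [BC] conjectured that every finite group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres.

The case $r=1$ is due to Swan [S1]. Adem–Smith [AS] and Jackson [J] proved the case $r=2$ for groups that involve no $\mathrm{Qd}(p)$ with $p$ odd. For $\mathrm{Qd}(p)$ itself the known results were negative. Ünlü [U] showed that it does not act on a finite homotopy sphere with rank one isotropy. Okay and Yalçın [OY] showed that no spherical fibration over its classifying space has an effective Euler class, a result also announced by Grodal. They also excluded free actions on finite complexes homotopy equivalent to $S^n\times S^n$. The 2026 survey [HY, Example 6.8] calls the existence of a free action of $\mathrm{Qd}(p)$ on a homotopy product of two spheres one of the most important open problems in the subject.

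We settle this problem and the conjecture.

**Theorem A.** *For every odd prime $p$, the group $\mathrm{Qd}(p)$ acts freely on a finite CW complex homotopy equivalent to $S^{p^2-2}\times S^{2p^2-2p-1}$.*

**Theorem B.** *For every odd prime $p$ there are constants $c,C>0$ with the following property. If $\mathrm{Qd}(p)$ acts freely on a finite CW complex homotopy equivalent to $S^n\times S^m$, with $n\le m$, then*
$$c\exp(cn)\le m\le \exp\big(C\log^3(n+1)\big).$$
*In particular, only finitely many pairs $(n,m)$ occur.*

**Corollary C.** *The Benson–Carlson conjecture is false. The following groups have rank two and act freely on no finite complex homotopy equivalent to a product of two spheres:*

1. *$\mathrm{Qd}(p)\times(\mathbb Z/r\rtimes\mathbb Z/s)$, where $p$ is an odd prime, $s$ is a sufficiently large prime, $r\equiv1 \pmod s$ is prime, and the second factor is nonabelian;*
2. *the simple groups $\mathrm{PSL}_3(r)$, for all sufficiently large primes $r\equiv 1\pmod 9$.*

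We do not compute the constants, and Theorem A does not assert an action on a manifold.

For Theorem A we replace the spheres by spaces of the image-of-$J$ spectrum. This reduces the construction to finding an ideal in connective K-theory that is closed under one operation. The first discrepancy between the sphere and the image of $J$ affects only the top cell.

For Theorem B we turn the k-invariants into $p$-adic analytic functions satisfying a differential equation. The lower bound is modelled on the fact that $(p^i,v_1^j)\subset BP_*$ is invariant only if $p^{i-1}\mid j$. The upper bound is a quantitative form of the obstruction in [OY], with an effective Lin–Gunawardena theorem in place of Lannes' theory.

**Notation.** Fix an odd prime $p$ and put $\nu=p(p-1)$. Let $G=V\rtimes \mathrm{SL}_2(p)$ with $V=\mathbb F_p^2$, and let $U\le \mathrm{SL}_2(p)$ have order $p$. The Sylow subgroup $P=V\rtimes U$ is extraspecial of exponent $p$. Let $Z$ be its centre and $W=P/Z$. The letter $E$ denotes any of the $p+1$ subgroups of order $p^2$ in $P$. Every elementary abelian $p$-subgroup of $G$ is conjugate into some $E$.

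For $(\mathbb Z/p)^2$, the mod $p$ reductions of even-degree integral classes form a polynomial ring $\mathbb F_p[x_1,x_2]$. Its $\mathrm{SL}_2(p)$-invariants are $\mathbb F_p[L,Q]$, where
$$L=x_1x_2^p-x_1^px_2,\qquad \prod_{i,j\in\mathbb F_p}(T-ix_1-jx_2)=T^{p^2}-QT^p+L^{p-1}T .$$
The polynomial degrees of $L$ and $Q$ are $p+1$ and $\nu$. The Steenrod operation $\mathcal P^1$ acts by $\mathcal P^1L=0$ and $\mathcal P^1Q=L^{p-1}$.

Group actions on spectra are Borel actions. The letters $c,C$ denote positive constants that depend only on $p$ and may change from line to line.

## 2. Proof of Theorem A

In this section $A=(p^2-1)/2$, $B=\nu$, $n=2A-1$, $m=2B-1$, $d=n+m$ and $q=2p-2$.

Let $\ell$ be the connective Adams summand, with $\pi_*\ell=\mathbb Z_{(p)}[v_1]$. Let $\Theta:\ell\to\Sigma^q\ell$ satisfy $v_1\Theta=\psi^{1+p}-1$, and let $j$ be its fibre. We use the following classical facts [R].

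- The unit $S^0_{(p)}\to j$ is an isomorphism on $\pi_i$ for $i<m-1$, and $\pi_ij=0$ for even $i>0$.
- The group $\pi_{m-1}S^0_{(p)}$ has order $p$, with generator $\beta_1$.
- The groups $\pi_i(S^n)_{(p)}$ and $\pi_i(S^m)_{(p)}$ are stable for $i<2pA-3$, hence for $i\le d-1$.

### 2.1. The k-invariants

**Proposition 2.1.** *There are $f\in\ell^{2A}(BG)$ and $g\in \ell^{2B}(BG)$ such that:*

1. *$\Theta f=\alpha f$ and $\Theta g=\gamma f+\delta g$, for classes $\alpha,\gamma,\delta$ of positive degree;*
2. *the mod $p$ reductions of $f$ and $g$ are coprime polynomials on every $E$, and on $Z$ the first vanishes and the second does not.*

*Proof.* We may complete $\ell$ at $p$, since this does not change $\ell^*(BG)$ in positive degrees. Choose a complex orientation $x$. As $\pi_*\ell$ lies in degrees divisible by $q$, we have $[\omega](x)=\omega x$ whenever $\omega^{p-1}=1$. By Weierstrass preparation, the Euler class of any character of order $p$ satisfies
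$$px=\epsilon v_1x^p \tag{2.1}$$
for a fixed unit $\epsilon\in\mathbb Z_p$.

Let $G$ act affinely on the set $V$, and put $\xi=\mathbb R[V]/\mathbb R$. This representation is orientable, hence $\ell$-orientable. Let $e\in\ell^{2A}(BG)$ be its Euler class. Put $E_0=Z\times U$, and let $z,u\in\ell^2(BE_0)$ be Euler classes of characters with kernels $U$ and $Z$. Write $\operatorname{tr}$ for the transfer from $E_0$ to $G$. Define
$$t=z^{p-1}u^{A-p+1},\quad \tau=\operatorname{tr}t,\quad \kappa=\operatorname{tr}z^{p-1},\quad f=e+\tau,\quad g=c_\nu(\xi\otimes\mathbb C).$$
Since $E_0$ is not transitive on $V$, we have $e|_{E_0}=0$. Hence $e\tau=e\kappa=0$.

*The class $g$.* On $P$, the representation $\xi\otimes\mathbb C$ is the sum of the $p-1$ Galois conjugates of $\rho\oplus\chi$. Here $\rho$ is irreducible of dimension $p$, and $\chi$ is a character with kernel $E_0$. Let $\sigma_i$ be the elementary symmetric functions in the $(p-1)$st powers of the Chern roots of $\rho\oplus\chi$. The identity $[\omega](x)=\omega x$ shows that $g|_P=\pm\sigma_p$, and that $e^2|_P$ is a unit multiple of $\sigma_{p+1}$.

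In $\ell^*(BU(p+1))$, the class $\Theta\sigma_p$ is a power series in the $\sigma_i$ that vanishes on $BU(p-1)$. It therefore lies in $(\sigma_p,\sigma_{p+1})$. Since $\operatorname{tr}_P^G(1)$ is a unit, we obtain $\Theta g\in(g,e^2)$ on $G$. As $e^2=ef$, this is the second equation in (1).

*Restrictions.* If $E\ne E_0$, then $E$ is simply transitive on $V$ and is not conjugate to $E_0$. Transfers to $E$ from proper subgroups vanish in mod $p$ cohomology. So $f$ and $g$ reduce on $E$ to nonzero multiples of $L^{(p-1)/2}$ and $Q$.

The group $N_G(E_0)/E_0$ has order $p(p-1)$. It acts through diagonal matrices and the substitution $z\mapsto z+u$. Since $\sum_i(z+iu)^{p-1}=-u^{p-1}$, the double coset formula shows that $\kappa$ and $\tau$ reduce on $E_0$ to $u^{p-1}$ and $u^A$. The class $g$ reduces there to $\pm(z^p-zu^{p-1})^{p-1}$. This proves (2).

*The class $f$.* We claim that the $\mathbb Z_p$-module $\operatorname{tr}(\ell^q(BE_0)\,t)$ is generated by $\kappa\tau$. Put $N=A+p-1\ge 2p$, and let $\Lambda$ be the span of the $z^iu^{N-i}$ with $i\le 2p-2$. By (2.1), $v_1z^pu=v_1zu^p$. Using this and (2.1) again, every element of degree $2N$ in the ideal $(pu,v_1u)$ lies in $p\Lambda$. In particular $\ell^q(BE_0)\,t\subset\Lambda$.

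The polynomials of degree at most $2p-2$ in $\mathbb F_p[z]$ have a basis consisting of the $z^i$ with $i\le p-1$ and the $z^i(z^p-z)$ with $i\le p-2$. All of these except $z^{p-1}$ have the form $h(z+1)-h(z)$ with $\deg h\le 2p-1<N$. Since the transfer is invariant under conjugation,
$$\operatorname{tr}\Lambda\subset \mathbb Z_p\operatorname{tr}(u^{p-1}t)+p\operatorname{tr}\Lambda .$$
By Nakayama's lemma, $\operatorname{tr}\Lambda$ is cyclic. It contains $\kappa\tau$, whose mod $p$ reduction is nonzero. This proves the claim.

Both $e$ and $t$ are Euler classes. So $\Theta e=\alpha_1e$ for some $\alpha_1$, and $\Theta t\in \ell^q(BE_0)\,t$. The claim gives $\Theta\tau-\alpha_1\tau=\lambda\kappa\tau$ for some $\lambda\in\mathbb Z_p$. Since $\kappa e=0$, we obtain $\Theta f=(\alpha_1+\lambda\kappa)f$. ∎

### 2.2. A fibration over BG

Write $\underline\ell_k$ and $\underline j_k$ for the spaces of the $p$-local spectra. Let $\mathcal N$ be the homotopy fibre of the map
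$$BG\times\underline\ell_{2A}\times\underline\ell_{2B}\to\underline\ell_{2A+q}\times\underline\ell_{2B+q}$$
representing $(\Theta w_1-\alpha w_1,\ \Theta w_2-\gamma w_1-\delta w_2)$, where $w_1,w_2$ are the tautological classes. Since $\alpha,\gamma,\delta$ have positive degree, $\mathcal N\to BG$ has fibre $\underline j_{2A}\times\underline j_{2B}$.

This fibration has a zero section. By Proposition 2.1 it also has a section lifting $(f,g)$. The fibrewise paths between the two sections form a fibration $\mathcal B_p\to BG$ with fibre $\underline j_n\times\underline j_m$. Its fundamental classes transgress to the images of $f$ and $g$ in $H^*(G;\mathbb Z_{(p)})$.

The cohomological period of $\mathrm{SL}_2(p)$ is $\operatorname{lcm}(4,p-1)$, which divides $2A$ and $2B$. By [S1], this group acts freely on finite-dimensional complexes homotopy equivalent to $S^n$ and $S^m$. Let $\mathcal B'\to BG$ be the Borel construction of their product, with $p$ inverted fibrewise.

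Both fibrations have fibrewise rationalization $BG\times K(\mathbb Q,n)\times K(\mathbb Q,m)$. Let $\mathcal B$ be their homotopy pullback over this space, and let $F$ be its universal cover. We take $F$ to be a free $G$-CW complex with finite skeleta. It has two properties.

- There is a $(d-1)$-connected map $S^n\times S^m\to F$. Its kernel on $\pi_{d-1}$ is generated by $\iota_n\beta_1$.
- The generators $x_n,x_m\in H^*(F;\mathbb Z)$ transgress to classes $\theta_1,\theta_2\in H^*(G;\mathbb Z)$. Their $p$-components come from $f$ and $g$. Both are nonzero on every subgroup of prime order different from $p$.

### 2.3. The finiteness obstruction

Let $K_i$ be the fibre of $\theta_i:\mathbb Z\to\mathbb Z[|\theta_i|]$ in the derived category of $\mathbb ZG$, and put $K=K_1\otimes K_2$. As in [BC], such a tensor product is perfect if the mod $r$ cohomology of every elementary abelian $r$-subgroup is finite over the ring generated by the classes used. Indeed, the Koszul homology is then finite, and Chouinard's theorem applies. Thus $K$ is perfect.

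**Lemma 2.2.** *The class of $K$ in $\tilde K_0(\mathbb ZG)$ is zero.*

*Proof.* By [S2] it suffices to restrict to hyperelementary subgroups $\Gamma$. A nontrivial element of $G$ of order prime to $p$ centralizes no nonzero element of $V$. It follows that either $\Gamma$ is a $p$-group or $p^2\nmid|\Gamma|$.

In the second case, some $\theta_i$ is nonzero on all subgroups of prime order in $\Gamma$. Then $K_i$ is perfect over $\mathbb Z\Gamma$. The complex $K$ is an extension of $K_i$ by an odd shift of $K_i$, so its class vanishes.

It remains to treat $P$. We use the vanishing of a circle transfer (compare [MP]). Let $\tilde P=S^1\cdot\rho(P)\subset U(p)$. Every complex representation of $P$ extends to $\tilde P$. So does every transfer of an even-degree integral class from a subgroup $E$, because that class extends to $S^1E$. Hence $\theta_1|_P$ extends to $B\tilde P$. We extend $\theta_2|_P$ as $\pm\sigma_p$, which restricts to a generator of $H^{2B}(BS^1;\mathbb Z)$.

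These extensions make $K$ a module over the dg algebra $\mathcal R=C_*(\tilde P)$, which has $H_0\mathcal R=\mathbb ZW$. By the choice of the second extension, $\mathbb ZW\otimes^{\mathbf L}_{\mathcal R}K=K_{hS^1}$ has finitely generated total homology. All elementary abelian $p$-subgroups of $\tilde P$ lie in $P$. By Quillen's theorem, $H^*(B\tilde P;\mathbb F_p)$ is therefore finite over the ring generated by the two classes, and $\mathbb F_p\otimes^{\mathbf L}_{\mathcal R}K$ is bounded. So $K_{hS^1}$ is perfect over $\mathbb ZW$. Since $\mathcal R$ is connective, $K$ is perfect over $\mathcal R$.

Now $K_0(\mathcal R)=K_0(\mathbb ZW)$, and $K_0(\mathbb ZP)\to K_0(\mathbb ZW)$ is onto [CR, §49]. So $K_0(\mathcal R)$ is generated by modules $\mathcal R\otimes_{\mathbb ZP}M$ with $M$ finitely generated projective. The space $\tilde P$ is the mapping torus of multiplication by a generator $\zeta$ of $Z$ on $P$. Such a module therefore restricts to the cone of $1-\zeta:M\to M$, whose class is zero. ∎

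### 2.4. The top cell

We now attach the top cells, in the spirit of [HU]. The transgressions give maps $C_*F\to K_i$, and the diagonal gives $C_*F\to K$. This map is an isomorphism on homology below degree $d$ and is onto in degree $d$.

Let $Y$ be the $(d-1)$-skeleton of $F$. The cone of $C_*Y\to K$ is perfect and has a single homology group $M$, which lies in degree $d$ and is $\mathbb Z$-free. So $M$ is projective, and it is stably free by Lemma 2.2. After adding free orbits of $(d-1)$-spheres to $Y$, mapped trivially to $F$, we may assume that $M$ is free.

The map $\pi_d(F,Y)=H_d(F,Y)\to M$ is onto. Attach free orbits of $d$-cells to $Y$ along lifts of a basis of $M$. We obtain a finite, free, simply connected $G$-complex $X$ over $F$ for which $C_*X\to K$ is a quasi-isomorphism. Thus $X$ has the cohomology ring of $S^n\times S^m$.

Up to homotopy, $X$ is $S^n\vee S^m$ with one $d$-cell attached, and the attaching map dies in $F$. Hence
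$$X\simeq (S^n\vee S^m)\cup_{[\iota_n,\iota_m]+\lambda\iota_n\beta_1}e^d\qquad\text{for some }\lambda\in\mathbb F_p .$$
It remains to show that $\lambda=0$.

The first exotic class $e_1\in H^m(BSF;\mathbb F_p)$ of stable spherical fibrations detects $\pi_m(BSF)_{(p)}\cong\mathbb Z/p$; see [GS], or the splitting of $BSF$ in [Ma, Chapter V]. The finite complex $X/Z$ is a Poincaré complex because its finite cover $X$ is one. So the Spivak fibration $\nu_X$ is pulled back from $X/Z$.

By Proposition 2.1(2), $x_m$ supports a nonzero differential in the spectral sequence for $X/Z$. Therefore $H^m(X/Z;\mathbb F_p)\to H^m(X;\mathbb F_p)$ is zero. Hence $e_1(\nu_X)=0$, and $\nu_X|_{S^m}$ is $p$-locally trivial.

The Thom spectrum of $\nu_X$ has cells in dimensions $0,n,m,d$. We have just shown that its $m$-cell is $p$-locally attached trivially. Also $\pi_{m-n}S^0_{(p)}=0$, so $\beta_1$ is nonzero on its bottom cell. This spectrum is a shift of the Spanier–Whitehead dual of $X_+$, in which the $m$-cell is attached by $\pm\lambda\beta_1$. So $\lambda=0$, and Theorem A is proved. ∎

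## 3. The k-invariants of an arbitrary action

From now on, $X\simeq S^n\times S^m$ is any finite free $G$-complex with $n\le m$. Then $n\ge1$ by Smith theory, and $n<m$ by [OY]. As $G$ is generated by elements of order $p$, it acts trivially on homology.

Let $M$ be the suspension spectrum of the unreduced suspension of $X$. Let $e:S^0\to M$ be the equivariant inclusion of the poles.

We use the following fact about the Milnor operation $\mathcal Q_1$.

**(Q)** *For $\Gamma=W$, $P$ or $G$, the operation $\mathcal Q_1$ sends every nonzero element of $H^{\mathrm{odd}}(\Gamma;\mathbb Z_{(p)})$ to a non-nilpotent class.*

For $W$, the odd cohomology is free over $\mathbb F_p[x_1,x_2]$ on one class of degree three, which $\mathcal Q_1$ sends to $\pm L$. For $P$, see [Y]. The case of $G$ follows by restriction to $P$.

**Lemma 3.1.** *The dimensions are odd, say $n=2A-1$ and $m=2B-1$. In degrees at most $2(A+B)-2$, the module $H^*(M_{hG};\mathbb Z_{(p)})$ is free over $H^*(G;\mathbb Z_{(p)})$ on classes $\mu_1,\mu_2$ of degrees $2A,2B$. The mod $p$ reductions $f,g$ of $e^*\mu_1,e^*\mu_2$ are coprime on each $E$. On $V$ they generate an ideal of $\mathbb F_p[L,Q]$ that is closed under the $\mathcal P^i$.*

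*Proof.* The Euler characteristic shows that $n$ and $m$ are not both even. Consider the mod $p$ Serre spectral sequence of $X/E$, whose limit is finite. Let $f$ be the transgression of $x_n$, and write $d_{m-n+1}x_m=hx_n$. Both $f$ and $h$ are reductions of integral classes, and $hf=0$.

Suppose that $f=0$. Then row $n$ of $E_\infty$ is $H^*(E)/(h,h')$, where $d_{m+1}(x_nx_m)=h'x_n$. Since this is finite, $h,h'$ is a regular sequence. So row $m$ dies, and what remains of the top row is a cyclic module. Then row $0$ of $E_\infty$ is the quotient of $H^*(E)$ by at most one element, which is infinite. Hence $f\neq0$.

If $n$ were even, then $h$ would be a polynomial, hence zero, and $0=d(x_n^2)=2fx_n$ would be a contradiction. So $n$ is odd, $f$ is a nonzero polynomial, and $h=0$. Row $0$ of $E_\infty$ is now $H^*(E)/(f,g)$, where $g$ is the transgression of $x_m$. Its finiteness shows that $m$ is odd and that $f,g$ are coprime.

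The class $h\in H^{m-n+1}(G;\mathbb Z_{(p)})$ has odd degree and vanishes on every $E$. It is zero by (Q) and Quillen's theorem, which gives $\mu_1$ and $\mu_2$. Finally, $(f,g)$ is the kernel of $H^*(V)\to H^*(X/V)$, and $H^*(V)$ is free over $\mathbb F_p[L,Q]$. This gives the last assertion. ∎

Let $MU$ denote $p$-local complex cobordism. Write $\mathrm F^l$ for the classes that vanish on the $(2l-1)$-skeleton.

**Lemma 3.2.** *Let $\Gamma$ be $W$ or $G$, and let $T$ be the homotopy orbit spectrum of a bounded below $\Gamma$-spectrum. Suppose that, in degrees at most $2l+4p$, the module $H^*(T;\mathbb Z_{(p)})$ is free over $H^*(\Gamma;\mathbb Z_{(p)})$ on finitely many classes $\mu_j$ of even degree less than $2l$. Then the $\mu_j$ lift to $MU^*(T^{(2l)})$. Every class in $MU^{\mathrm{even}}(T^{(2l)})$ is congruent modulo $\mathrm F^l$ to an $MU^*(B\Gamma)$-linear combination of the lifts.*

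*Proof.* Write $\mathcal Q_1\mu_i=\sum_j\theta_{ij}\mu_j$, with $\theta_{ij}$ integral of odd degree. The identity $\mathcal Q_1^2=0$ expresses $\mathcal Q_1\theta_{ij}$ as a sum of products of odd classes. So $\theta_{ij}=0$ by (Q). It follows that $\mathcal Q_1$ is injective on the odd integral cohomology of $T$ in degrees below $2l$.

The first Atiyah–Hirzebruch differential is a unit multiple of $v_1\mathcal Q_1$. It removes all odd classes in this range, so the even classes extend over $T^{(2l)}$. The same argument shows that $H^{\mathrm{even}}(\Gamma;\mathbb Z_{(p)})$ lifts to $MU^*(B\Gamma)$. The last assertion follows by successively subtracting leading terms. ∎

Let $s_i$, for $i\ge1$, be the Landweber–Novikov derivation with $s_ix=x^{i+1}$ on Euler classes of line bundles. Suppose that $A>2p+1$. Apply Lemma 3.2 to $M$ and to $S^0$, and pull back along $e$. We obtain lifts $\tilde f,\tilde g\in MU^*(BG)$ of $f,g$ such that
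$$s_i\tilde f,\ s_i\tilde g\ \in\ (\tilde f,\tilde g)+\mathrm F^{A+B-2p-1}\qquad\text{for all } i. \tag{3.1}$$

## 4. Cobordism classes as analytic functions

We work over $\mathbb C_p$, with $|p|=1/p$, and take all radii in $p^{\mathbb Q}$. Choose $\varpi$ with $\varpi^{p^2-1}=p$. Fix $R_0>1$ such that $\varepsilon:=|\varpi|R_0^{1/\nu}<1$.

For $|t|\le R_0$, consider the $p$-typical formal group law with Araki generators $v_1=pt$, $v_2=p$, and $v_i=0$ for $i>2$. It is obtained from the integral law with $v_1=\varpi^\nu t$ and $v_2=1$ by the change of variable $x=\varpi y$. So it has $p^2$ points of $p$-torsion. The Newton polygon gives their sizes.

- If $|t|\le1$, all nonzero torsion points have $|y|=1$.
- If $|t|=R>1$, then $p^2-p$ of them have $|y|=R^{1/\nu}$. The others form a subgroup of order $p$, whose nonzero points have $|y|=R^{-1/(p-1)}$.

Let $\Omega$ be the space of triples $(t,y_1,y_2)$ in which $y_1,y_2$ is a basis of the $p$-torsion. It is a finite étale $\mathrm{GL}_2(p)$-cover of the disc $|t|\le R_0$. Substitution turns each homogeneous element of
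$$MU^*(B(\mathbb Z/p)^2)=MU^*[[y_1,y_2]]/([p]y_1,[p]y_2)$$
into an analytic function on $\Omega$. For $1\le R\le R_0$, write $|h|_R$ for the supremum of $|h|$ over $|t|\le R$.

An element of $MU^{-2j}$ takes values of size at most $|\varpi|^j$, and $\mathrm F^l$ is spanned topologically by monomials of degree at least $l$ in $y_1,y_2$. Therefore
$$|h|_R\le R^{k/\nu}\varepsilon^{\,l-k}\qquad\text{if } h\in \mathrm F^l\text{ has degree }2k\text{ and }l\ge k. \tag{4.1}$$

Suppose that $|t|\le1$. Modulo $p$ the group law is then additive, and a class $h$ takes the value $\bar h(y_1,y_2)$, where $\bar h$ is its mod $p$ reduction. The torsion points reduce to the roots of $y^{p^2}+ty^p+y$. Thus $Q\equiv -t$ and $L^{p-1}\equiv1\pmod p$.

The cover $\Omega/\mathrm{SL}_2(p)$ is cyclic of degree $p-1$, so it is trivial by Kummer theory. Choose its component with $L\equiv1$. On this component, every $h\in MU^*(BG)$ defines, by restriction to $V$, a power series $h(t)$. Its coefficients are integral, and
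$$h(t)\equiv \bar h|_{L=1,\ Q=-t}\pmod p. \tag{4.2}$$

**Lemma 4.1.** *Let $h,h_1,h_2$ have degrees $2k,2k_1,2k_2$. Suppose that $s_ih\in(h_1,h_2)+\mathrm F^l$ for all $i$, where $l\ge k$. Then*
$$\frac{dh}{dt}=M_1h_1+M_2h_2+r,\qquad |M_j|_R\le CR^{(k-k_j)/\nu},\qquad |r|_R\le CR^{k/\nu}\varepsilon^{(l-k)/2}.$$
*If the hypothesis holds in $MU^*(BG)$, then $M_1,M_2,r$ define power series in $t$.*

*Proof.* Let $\log(y)$ be the logarithm of the group law. Define $c_i(t)$ by
$$\sum_{i\ge1} c_iy^{i+1}=-\,\partial_t\log(y)\big/\partial_y\log(y).$$
The derivative of the logarithm of an integral formal group law is an integral unit. Rescaling gives $|c_i|\le(i+1)|\varpi|^i$.

The class $\log(y)$ comes from the rational sphere, so $s_i$ kills it. This means that applying $s_i$ to the coefficients of $\log(y)$ gives $-y^{i+1}\partial_y\log(y)$. Hence $\sum c_is_i$ and $d/dt$ agree on $MU^*$. They also agree on $y_1$ and $y_2$, as one sees by differentiating $\log(y_j)=0$. Both are derivations, so $dh/dt=\sum_i c_i\,s_ih$. The series converges by (4.1). Substituting the hypothesis and applying (4.1) to each term gives the estimates. ∎

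## 5. The lower bound

We may assume that $A$ is large. Let $F_1,F_2$ be $\tilde f,\tilde g$, ordered so that $L$ does not divide $\bar F_1\in\mathbb F_p[L,Q]$. Write $\nu b_i$ for the polynomial degree of $\bar F_i$. Then $b_1$ is an integer and $\nu b_2\ge A$.

For $j\ge1$, set $L=1$ and let $\bar m_j\in\mathbb F_p$ be the sum of the residues of $Q^{j-1}dQ/\bar F_1\bar F_2$ at the zeros of $\bar F_1$. The residue pairing is nondegenerate, so $\bar m_{j_1}\ne0$ for some $j_1\le b_1$.

The next proof extracts $p$th roots, an idea used in [O] and [OY].

**Lemma 5.1.** *Let $q$ be a power of $p$ with $(p^2+1)q\le A$. If $j\le b_1+q$ and $\bar m_j\ne0$, then $q$ divides $j$.*

*Proof.* Put $\mathcal D=\mathbb F_p[L,Q]$. Let $\mathcal H$ be the injective hull of its residue field, with basis $L^{-i}Q^{-j}$ for $i,j\ge1$. Choose a homogeneous $J$ with $J\bar F_2\equiv L^N\pmod{\bar F_1}$ for some $N$. Expanding $J/(L^N\bar F_1)$ in powers of $Q^{-1}$ gives
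$$\phi=\sum \bar m_jL^{-i}Q^{-j}\in\mathcal H,\qquad (p+1)i+\nu j=A+B .$$
The annihilator of $\phi$ is $(L^N,\bar F_1):J=(\bar F_1,\bar F_2)$, which is closed under Steenrod operations.

This annihilator therefore kills $\mathcal P^1\phi$, where $\mathcal P^1=L^{p-1}\partial_Q$. By Matlis duality, $\mathcal P^1\phi\in\mathcal D\phi$. But $\mathcal D$ is zero in polynomial degree $p-1$, so $\mathcal P^1\phi=0$. Thus $p\mid j$ in every term with $i\ge p$. By homogeneity, all the exponents $i$ are congruent modulo $p$. Hence $L^w\phi=\phi_1^p$ for some $0\le w<p$ and some $\phi_1\in\mathcal H$, where the $p$th power is taken monomial by monomial.

The total power $\mathcal P(L)$ is $L$ times a polynomial with constant term $1$, and $\mathcal P(h^p)=\mathcal P(h)^p$. So the annihilators of $L^w\phi$ and of $\phi_1$ are again closed under Steenrod operations. Iterating, $L^w\phi$ is a $q$th power for some $w<q$. Hence $q\mid j$ in every term with $i\ge q$. Finally, $j\le b_1+q$ implies $(p+1)i\ge A-\nu q\ge(p+1)q$. ∎

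Now regard $F_1,F_2$ as power series. By (4.1) and (4.2), $|F_1|_R=R^{b_1}$ for $1\le R<R_0$, and the zeros of $F_1$ in these discs lie in $|t|\le1$. By (3.1) and Lemma 4.1,
$$F_i'=M_{i1}F_1+M_{i2}F_2+r_i,\qquad |M_{ij}|_R\le CR^{b_i-b_j},\qquad |r_i|_1\le C\varepsilon^{A/2}.$$

Write $\operatorname{Res}$ for the sum of the residues at these zeros of $F_1$. On the unit disc, $F_1$ is a unit times a monic integral polynomial, and $F_2$ is invertible modulo its powers. So $|\operatorname{Res}(h/F_1^iF_2^j)|\le|h|_1$, and these residues commute with reduction modulo $p$.

Put $\Phi(h)=\operatorname{Res}(h/F_1F_2)$ and $\alpha=M_{11}+M_{22}$. The derivative of $h/F_1F_2$ has no residues, and $hM_{21}/F_2^2$ has no poles at the zeros of $F_1$. Hence
$$\Phi(h'-\alpha h)=\operatorname{Res}\Big(\frac{hM_{12}}{F_1^2}+\frac{hr_1}{F_1^2F_2}+\frac{hr_2}{F_1F_2^2}\Big).$$
Estimating the first term on the circle $|t|=R$ gives
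$$|\Phi(h'-\alpha h)|\le C\big(|h|_RR^{-b_1-b_2}+|h|_1\varepsilon^{A/2}\big). \tag{5.1}$$

Write $\alpha=\sum_{l\ge1}l\alpha_lt^{l-1}$, so that $|\alpha_l|\le ClR_0^{-l}$. Call $l$ *bad* if $|\alpha_l|>|p|$. All bad $l$ are at most some $l_0$ that depends only on $p$.

Let $\gamma$ be the sum of $\alpha_lt^l$ over the indices that are not bad. There is $R\in(1,R_0)$, depending only on $p$, with $|\gamma|_R\le|p|^{2/3}$. Then $\exp\gamma$ converges for $|t|\le R$, has norm $1$ there, and is congruent to $1$ modulo $p$.

Put $m_j=\Phi(t^{j-1}\exp\gamma)$, so that $m_j\equiv\pm\bar m_j\pmod p$. Taking $h=t^j\exp\gamma$ in (5.1) gives
$$\Big|\,jm_j-\sum_{l\ \mathrm{bad}}l\alpha_l\,m_{j+l}\Big|\le C\exp(-cA)\qquad(1\le j\le b_1). \tag{5.2}$$

Fix a power $q>l_0$ of $p$. By Lemma 5.1, $q\mid j_1$, and $|m_j|\le|p|$ for every other $j$ within distance $l_0$ of $j_1$. Suppose that there is a bad index. Choose a bad $l$ with $|l\alpha_l|$ maximal, and take $j=j_1-l$ in (5.2). Then $|jm_j|\le|pl|<|l\alpha_l|$, so $l\alpha_lm_{j_1}$ is the unique largest term. Its size is at least $|p|/l_0$, which contradicts (5.2) for large $A$.

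So there is no bad index. Taking $j=j_1$ in (5.2) now shows that the $p$-adic absolute value of $j_1$ is at most $C\exp(-cA)$. Hence $B\ge j_1\ge c\exp(cA)$, which is the lower bound in Theorem B. ∎

## 6. Sections of truncated spheres

Choose $p+1$ characters of $W$ whose kernels are the subgroups $\bar E=E/Z$. Let $S_D$ be the unit sphere in $D$ copies of their sum, and put $\mathcal Y=(S_D)_{hW}$.

Multiplication by $L^D$ is injective on the integral cohomology of $W$ in positive degrees. By the Gysin sequence, $H^{\mathrm{even}}(W;\mathbb Z)\to H^{\mathrm{even}}(\mathcal Y;\mathbb Z)$ is onto, and $p$ kills the torsion of $H^*(\mathcal Y;\mathbb Z)$.

**Proposition 6.1.** *Let $a\ge1$, and let $\eta$ be a $W$-spectrum whose underlying spectrum is $\Sigma^{2a}\tau_{\le 2D}S^0_{(p)}$. Suppose that some $W$-map $(S_D)_+\to\eta$ pulls the mod $p$ Thom class back to a class in $H^{2a}(\mathcal Y)$ that is nonzero on each $B\bar E$. Then $D\le C\log(2a)$.*

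*Proof.* We may assume that $D>2p$. Apply Lemma 3.2 to $\eta$ with $l=a+D-2p$, and pull back to $\mathcal Y$. By the surjectivity just noted, even cobordism classes on $\mathcal Y$ lift to $BW$ compatibly with the skeletal filtration. The kernel of $MU^*(BW)\to MU^*(\mathcal Y)$ is generated by $\tilde L^D$, where $\tilde L$ is the product of the Euler classes of the $p+1$ characters. We obtain $h\in MU^{2a}(BW)$, whose reduction has no zero in $\mathbb P^1(\mathbb F_p)$, such that
$$s_ih\in(h,\tilde L^D)+\mathrm F^{a+D-2p}\qquad\text{for all }i.$$

Consider a point of $\Omega$ with $|t|=R>1$. The sizes of the torsion points give $|\tilde L|=1$ and $|h|=R^{a/\nu}$. For fixed $R$, Lemma 4.1 therefore gives $|h'/h-M_1|\le C\exp(-cD)$ at all such points.

Let $N(t)$ be the norm of $h$ from $\Omega$ to the disc. The cover has degree $(p^2-1)\nu$, so $|N(t)|=|t|^{a(p^2-1)}$ for $|t|>1$. Hence the coefficient of $t^{-1}$ in $N'/N$ on the circle $|t|=R$ is $a(p^2-1)$. On the other hand, $N'/N=\operatorname{Tr}(h'/h)$ is within $C\exp(-cD)$ of the power series $\operatorname{Tr}M_1$. Thus $1/a\le|a|\le C\exp(-cD)$. ∎

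## 7. The upper bound

When $B$ is very large, $M$ behaves like a sphere in a long range of degrees. We construct a truncation of the "$Z$-fixed sphere" and apply Proposition 6.1 to it.

### 7.1. An effective Lin–Gunawardena theorem

Let $\mathcal A$ be the Steenrod algebra. Let $\mathcal A_r$ be the subalgebra generated by $\beta,\mathcal P^1,\dots,\mathcal P^{p^{r-1}}$. Its top degree $d_r$ is at most $Crp^r$.

Let $R_+F=\Sigma\hat H^*(Z)\otimes F$ be the Singer construction on an $\mathcal A$-module $F$, with its natural map $\epsilon:R_+F\to F$; see [AGM] and [LR]. We use the decomposition
$$\operatorname{Tor}^{\mathcal A_r}_{s,t}(\mathbb F_p,R_+F)\cong\bigoplus_{j\in p^r\mathbb Z}\operatorname{Tor}^{\mathcal A_{r-1}}_{s,t-2j}(\mathbb F_p,F). \tag{7.1}$$
Passing from $r$ to $r+1$ kills the summands with $p^{r+1}\nmid j$ and is the natural map on the others. The map to $\operatorname{Tor}^{\mathcal A}(\mathbb F_p,F)$ induced by $\epsilon$ is the projection to $j=0$ followed by the natural map.

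These statements come from [AGM, §2], which extends [LDMA]. There the $\Sigma_p$-version of $R_+F$ is identified with $B_r\otimes_{\mathcal A_{r-1}}F$, where $B_r$ is $\mathcal A_r$-free on the symbols $\mathcal P^k$ with $k\in p^r\mathbb Z$. Over $\mathcal A_r$, the module $R_+F$ is the sum of $p-1$ translates of that version by powers of $z^{p^r}$, where $z$ generates $H^2(Z)$. Applying this to a free resolution of $F$ gives (7.1).

For an $\mathcal A$-module $N$, consider the subcomplex of the bar complex $\mathcal A^{\otimes\bullet}\otimes N$ in which the factors from $\mathcal A$ have total degree at most $k$. Write $\operatorname{Ext}^{s,t}_{[k]}(N)$ for the cohomology of its dual.

**Lemma 7.1.** *For $\sigma,k\ge2$ there is an integer $k^+$, with $k\le k^+\le Ck(\sigma\log(\sigma k))^2$, that has the following property. Let $s\le\sigma$, and let $F$ be finite and concentrated in degrees $[t-k,t+k]$. Then*
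$$\epsilon^*:\operatorname{Ext}^{s,t}_{\mathcal A}(F,\mathbb F_p)\to\operatorname{Ext}^{s,t}_{[k^+]}(R_+F)$$
*is injective, and the two groups have the same image in $\operatorname{Ext}^{s,t}_{[k]}(R_+F)$.*

*Proof.* Choose $r$ minimal with $p^{r-1}>k$, and $r'$ minimal with $p^{r'}>\sigma d_r+k$. Put $k^+=(\sigma+1)d_{r'}$. For $s\le\sigma$, restriction factors as
$$\operatorname{Ext}_{[k^+]}\to\operatorname{Ext}_{\mathcal A_{r'}}\to\operatorname{Ext}_{\mathcal A_r}\to\operatorname{Ext}_{[k]} .$$
By the dual of (7.1), the middle map lands in the summands with $p^{r'}\mid j$. Those with $j\ne0$ vanish for degree reasons. The summand $j=0$ is $\operatorname{Ext}^{s,t}_{\mathcal A}(F,\mathbb F_p)$, because $\mathcal A_{r-1}=\mathcal A$ in degrees at most $k$. ∎

### 7.2. A tower of Tate spectra

Choose $D=O(\log 2A)$ larger than the bound of Proposition 6.1 for every $a\le A$. Put
$$d=2D(p+1),\qquad N=4D+4,\qquad \sigma=d+2N+2 .$$
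Define $k_0=(2A+\sigma)^+$ and $k_{i+1}=k_i^+$. We will use only $O(D^2)$ terms of this sequence, and these are at most $\exp(C\log^3 2A)$. So it suffices to derive a contradiction when $B>pA$ and $2B-2A$ exceeds all the $k_i$ that are used.

Since $B>pA$, every $\mathcal P^i\mu_1$ with $i\le A$ is a multiple of $\mu_1$. So $f$ divides $\mathcal P(f)$. By Serre's theorem on ideals closed under Steenrod operations, each $f|_E$ is a product of linear forms. Up to a nonzero scalar, it is the Euler class of a complex representation $V_E$ of $E$.

On $Z$, the class $\mathcal P(\mu_1)/\mu_1$ restricts, in our range, to $(1+z^{p-1})^{A-\dim V_E^Z}$. Hence $a=\dim V_E^Z$ is independent of $E$. By $\mathrm{SL}_2(p)$-invariance, $f|_V$ is a scalar multiple of a power of $L$, so $a=A/(p+1)\ge1$.

Let $H^\bullet=H\mathbb F_p^{\wedge(\bullet+1)}$ be the standard cosimplicial ring spectrum. Define cosimplicial $W$-spectra
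$$Y_i^\bullet=\big(\tau_{\le 2A+k_i}(H^\bullet\wedge M)\big)^{tZ}.$$
They are modules over $H^\bullet$, and $e$ gives compatible equivariant coaugmentations $S^0\to Y_i^\bullet$. A *step* means passing along $Y_{i+1}^\bullet\to Y_i^\bullet$. We start at a large index and suppress the index when convenient.

The class $\mu_1$ identifies $\tau_{\le 2A+k_i}(H^s\wedge M)$ equivariantly with $\Sigma^{2A}\tau_{\le k_i}H^s$, with trivial action. Up to homotopy, the cosimplicial structure is then determined by the Steenrod operations on $\mu_1$. Over $E$, these agree with the operations on the Thom class of $V_E$, since $f|_E$ is not a zero divisor. Choose a splitting $E=Z\times\bar E$. We obtain
$$Y_i^\bullet\cong(\tau_{\le k_i}H^\bullet)^{tZ}\wedge S^{V_E^Z} \tag{7.2}$$
as cosimplicial objects in the homotopy category of $\bar E$-spectra. Each $Y_i^s$ is a generalized Eilenberg–Mac Lane spectrum with trivial $\bar E$-action. In particular, $W$ acts trivially on its homotopy groups.

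For a finite spectrum $T$, the continuous cohomology of $T^{tZ}$ is $R_+\mathbb F_p\otimes H^*T\cong R_+H^*T$ ([AGM], [LR]). The cosimplicial group $\pi_*((H^\bullet)^{tZ}\wedge T)$ is the dual of its bar complex. Truncating gives
$$H^s\pi_t\big((\tau_{\le k}H^\bullet)^{tZ}\wedge T\big)=\operatorname{Ext}^{s,t}_{[k]}(R_+H^*T). \tag{7.3}$$

We also use an elementary observation about towers of cosimplicial spectra.

**(T)** *Suppose that every step is zero on $H^s\pi_{j+s}$ for all $s<b$. Then, after $b$ steps, every element of $\pi_j\operatorname{Tot}^b$ vanishes in $\pi_j\operatorname{Tot}^{b-1}$.*

Indeed, an element that vanishes in $\operatorname{Tot}^{s-1}$, with $s<b$, determines an $s$-cocycle. One step later this is a coboundary, and the element vanishes in $\operatorname{Tot}^s$.

### 7.3. Lifting the section

Put $Y_<^\bullet=\tau_{<2a}Y^\bullet$, truncating levelwise. We claim that every step is zero on $H^s\pi_t\big((Y_<^\bullet)^{h\Gamma}\big)$ for $s\le\sigma$, $t\ge0$, and $\Gamma=1$ or $\bar E$.

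These groups vanish for $t\ge2a$, so assume that $t<2a$. For $\Gamma=1$, use (7.3) with $T=S^{2a}$.

For $\Gamma=\bar E$, the group $\pi_t(Y_<^s)^{h\bar E}$ is the quotient of $\prod_lH^l(\bar E;\pi_{t+l}Y^s)$ by the terms with $l\ge2a-t$. This quotient is also $\pi_t$ of the sections of $Y^s$ over the standard $(2a-t-1)$-skeleton of $B\bar E$. By (7.2), we may use (7.3) with $T$ the spectrum of sections of $S^{V_E^Z}$ over that skeleton.

In both cases $T$ has cells only in dimensions $t+1,\dots,2a$. So $\operatorname{Ext}_{\mathcal A}^{s,t}(H^*T,\mathbb F_p)=0$, and the claim follows from Lemma 7.1.

The sphere $S_D$ has dimension $d-1$, and its stabilizers are $1$ and the $\bar E$. Apply (T) to the cells of each dimension in turn. After $d\sigma$ steps, the map $(S_D)_+\to\operatorname{Tot}^{\sigma-d}Y_<^\bullet$ induced by $e$ is null. We therefore obtain an equivariant lift
$$(S_D)_+\to\operatorname{Tot}^{2N+2}\tau_{\ge2a}Y^\bullet . \tag{7.4}$$

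### 7.4. The fixed sphere

Put
$$\bar Y^\bullet=\Sigma^{-2a}\tau_{[2a,2a+N]}Y^\bullet,\qquad \bar H^\bullet=\tau_{\le N}H^\bullet,\qquad \mathbb S_N=\operatorname{Tot}\bar H^\bullet .$$
Multiplication by a generator of $\pi_0\bar Y^0=\mathbb F_p$ gives an injection of cosimplicial groups $\pi_t\bar H^\bullet\to\pi_t\bar Y^\bullet$, which is dual to $\epsilon$. By Lemma 7.1 and the long exact sequence,
$$\text{every step is zero on } H^s\big(\pi_t\bar Y^\bullet/\pi_t\bar H^\bullet\big)\text{ for } s<\sigma. \tag{7.5}$$

Let $\mathcal M_i$ be the space of pairs $(\eta,\iota)$ of the following kind. The object $\eta$ is a free $\mathbb S_N$-module of rank one, and $\iota:\eta\to\operatorname{Tot}\bar Y_i^\bullet$ is a module map that is onto $\pi_0\bar Y_i^0$. The group $W$ acts on $\mathcal M_i$. We show that there is a homotopy fixed point after $O(N^2)$ steps.

First, the obstructions to lifting the generator of $\pi_0\bar Y^0$ through the Tot tower lie in $H^{s+1}\pi_s\bar Y^\bullet$, for $1\le s\le N$. Since $\operatorname{Ext}_{\mathcal A}^{s+1,s}(\mathbb F_p,\mathbb F_p)=0$, each dies after one step. So $\mathcal M_i$ is nonempty after $N$ steps.

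Next, a point $(\eta,\iota)$ gives a map $\bar H^\bullet\wedge_{\mathbb S_N}\eta\to\bar Y^\bullet$. Let $J^\bullet$ be its cofibre. The homotopy groups of $J^\bullet$ are the quotients in (7.5), and they lie in degrees $0,\dots,N$. By (T), every class in $\pi_j\operatorname{Tot}J^\bullet$ with $j\ge0$ dies after $N+1$ steps.

The case $j=0$ shows that any two points of $\mathcal M_i$ become connected after $N+1$ steps. For $j\ge1$, the group $\pi_j\mathcal M_i$ at the given point is $\pi_j\operatorname{Tot}J^\bullet$. It therefore dies after $N+1$ steps, and it is zero for $j>N$. We can now construct a section over $BW$ one skeleton at a time, using $(N+1)^2$ steps in all.

Thus we have a rank one $\mathbb S_N$-module $\eta$ with a $W$-action, and an equivariant cofibre sequence
$$\bar H^\bullet\wedge_{\mathbb S_N}\eta\to\bar Y^\bullet\to J^\bullet .$$

Consider the image of (7.4) in $\Sigma^{2a}\operatorname{Tot}^{2N+2}J^\bullet$. Filter $J^\bullet$ by its $N+1$ levelwise Postnikov layers. A partial totalization of a layer is a complex of $\mathbb F_p$-vector spaces with trivial $W$-action. By (7.5), one step followed by $\operatorname{Tot}^b\to\operatorname{Tot}^{b-1}$ is zero on the homology of this complex, so it is equivariantly null.

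After $N+1$ steps, our map is therefore null in $\Sigma^{2a}\operatorname{Tot}^{N+1}J^\bullet$. The normalized cochains of $\bar H^\bullet$ vanish above degree $N$, so $\operatorname{Tot}^{N+1}\bar H^\bullet=\mathbb S_N$. We obtain a lift
$$e':(S_D)_+\to\Sigma^{2a}\eta .$$

The pullback of the mod $p$ Thom class along $e'$ is nonzero on each $B\bar E$. To see this, note that its image in $\pi_0(\tau_{\le2a}Y^0)^{h\bar E}$ is the class of $e$. That class is $f|_E$ modulo $y^{a+1}$, where $y$ generates $H^2(\bar E)$. It is nonzero because $y$ divides $f|_E$ exactly $a$ times.

### 7.5. Conclusion

The Tot spectral sequence of $\mathbb S_b$ has as its $E_2$-term the part of the Adams $E_2$-term with $t\le b$. The Adams $E_2$-term vanishes for $0<t-s<s$. Hence, for $b\ge4D+2$, the unit $S^0_{(p)}\to\mathbb S_b$ is an isomorphism on $\pi_1,\dots,\pi_{2D}$, and $\pi_0\mathbb S_b=\mathbb Z/p^{b+1}$.

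Extend scalars from $\mathbb S_N$ to $\mathbb S_{N-1}$. Since $W$ has exponent $p$, it now acts trivially on $\pi_0\eta$. So $e'$ defines a class in $H^{2a}(\mathcal Y;\mathbb Z/p^N)$.

Extend scalars once more, to $\mathbb S_{N-2}$. This multiplies the integral Bockstein of the class by $p$, which kills it. Therefore $e'$ lifts to the $2a$-fold suspension of the homotopy pullback of
$$\tau_{\le2D}\eta\to H\mathbb Z/p^{N-1}\leftarrow H\mathbb Z_{(p)} .$$
The underlying spectrum of this pullback is $\tau_{\le2D}S^0_{(p)}$. By the choice of $D$, this contradicts Proposition 6.1.

Hence $B\le\exp(C\log^3 2A)$. Together with Section 5, this proves Theorem B. ∎

## 8. Proof of Corollary C

The groups in (1) have rank two once $s>|G|$. The group $\mathrm{PSL}_3(r)$ has rank two, and for $r\equiv1\pmod 9$ it contains the Hessian group $\mathrm{Qd}(3)$ [Mi]. It also contains $\mathbb Z/r\rtimes\mathbb Z/s$ with faithful action, where in this case we put $s=r-1$.

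Suppose that one of these groups acts freely on a finite complex $X\simeq S^n\times S^m$. By Theorem B, $n+m$ is bounded independently of $r$ and $s$. Also $n\neq m$.

The subgroup $\Gamma=\mathbb Z/r\rtimes\mathbb Z/s$ acts trivially on $H^*(X)$, since it has odd order in case (1) and lies in a simple group in case (2). We have $H^i(\Gamma;\mathbb F_r)=0$ for $0<i<2s-1$. So when $2s-1>n+m+1$, the mod $r$ Serre spectral sequence of $X/\Gamma$ collapses. Then $H^*(X/\Gamma;\mathbb F_r)$ is infinite-dimensional, which is impossible. ∎
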